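\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{rthm}{Theorem}
\newtheorem{rcor}[rthm]{Corollary}
\newtheorem{rprop}[rthm]{Proposition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ov}{\overline}
\newcommand{\Qbar}{\ov{\mathbb Q}}
\newcommand{\bbP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\hh}{\widehat h}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\newcommand{\adeg}{\widehat{\deg}}
\newcommand{\ess}{\zeta_{\mathrm{ess}}}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\cdiv}{div}

\title[A polynomial new gap principle]{A polynomial new gap principle for semiabelian varieties in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

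\begin{abstract}
We prove the new gap principle for semiabelian varieties over all globally valued fields, with constants that are polynomial in the degree and independent of the characteristic. For a subvariety of degree $d$ in a group of dimension $n$, the gap is $c(n)d^{-Cn}$ times the height of the group, where $C$ is absolute. No exponent smaller than $2n-4$ is possible. In small characteristic the Faltings height has to be minimized over isogenies, and we bound their degree polynomially as well.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The new gap principle of Gao, Ge and K\"uhne \cite{GGK} bounds the height of a general point on a subvariety of an abelian variety over $\Qbar$ from below by a multiple of the Faltings height. Hultberg \cite{Hul} extended it to semiabelian varieties over globally valued fields (GVFs) of zero or large characteristic, and to every characteristic when the abelian quotient is an elliptic curve. A related uniform statement over $\Qbar$ is due to Han, Luo and Yu \cite{HLY}. Lin, Lu and Yap \cite{LLY} then proved the Bogomolov conjecture over every GVF, together with a gap principle for abelian varieties in every characteristic. None of these results says how the gap depends on the degree of the subvariety.

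In this article we treat all semiabelian varieties over all GVFs, prove that the dependence is polynomial, and determine the order of growth of the exponent.

Let $K$ be an algebraically closed GVF. Let $\pi:G\to A$ be the extension of an abelian variety by $\Gm^t$ given by $Q_1,\dots,Q_t\in A^\vee(K)$, and let $M$ be an ample symmetric line bundle on $A$. We compactify $G$ as a $(\bbP^1)^t$-bundle $\ov G$ with boundary divisor $\rho$. Degrees are taken with respect to $M+\rho$, and $\hh=\hh_M+h_\rho$ is the canonical height. For $Q=\phi_M(x)\in A^\vee(K)$ put $\hh(Q)=\hh_M(x)$. As in \cite{Hul}, the height of the group is
\[
h(G)=\hF(A)+\hh(Q_1)+\dots+\hh(Q_t).
\]

In positive characteristic this height has to be modified, as noted in \cite{LLY}. For instance, a non-constant supersingular abelian surface has positive Faltings height, but it contains images of constant curves, on which points of height $0$ are dense. In characteristic $p$ we therefore define $h_N(G)$ by replacing $\hF(A)$ with the infimum of $\hF(A')$ over all isogenies $A'\to A$ of degree at most $N$, defined over GVF extensions of $K$. In characteristic $0$ we put $h_N(G)=h(G)$.

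\begin{rthm}[Polynomial new gap principle]\label{thm:main}
There are an absolute constant $C$ and constants $c(n)>0$ with the following property. Put
\[
c_1=c(n)\,d^{-Cn},\qquad c_2=c(n)^{-1}d^{Cn^2}.
\]
Let $G$ be a semiabelian variety of dimension $n\ge2$ over an algebraically closed GVF $K$. Let $X\subset G$ be an integral closed subvariety of degree at most $d$ with finite stabilizer, such that $X-X$ generates $G$. Then
\[
\bigl\{P\in X(K)\ \big|\ \hh(P)<c_1\max\{\height(2),h_{c_2}(G)\}\bigr\}
\]
lies in a proper closed subset of $X$ of degree at most $c_2$.
\end{rthm}

\begin{rcor}\label{cor:main}
One may replace $h_{c_2}(G)$ by $h(G)$ if the characteristic is $0$ or exceeds $c_2$. If $A$ is ordinary, one may do so in every characteristic, after replacing $c_1$ by $c_1/c_2$.
\end{rcor}

Thus the gap, the degree of the exceptional set and the bound on the characteristic in the theorems of \cite{Hul} can all be taken polynomial in $d$. The exponent of the gap is optimal up to the value of $C$.

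\begin{rprop}\label{prop:lower}
Let $n\ge3$. Over $\Qbar$, and over $\ov{k(T)}$ for every field $k$, the conclusion of Theorem \ref{thm:main} forces $c_1=O(d^{-(2n-4)})$ as $d\to\infty$, whatever the choice of $c_2$.
\end{rprop}

We do not determine the exact exponent, and we do not compute $C$ or $c(n)$. The examples for Proposition \ref{prop:lower} use the extension classes. For abelian varieties over $\Qbar$ one may hope for the exponent $1$, which our method does not reach.

Lower bounds polynomial in the degree were obtained over $\Qbar$ by David and Philippon. Their bound for general abelian varieties \cite{DP02} becomes weaker as the height of $A$ grows, and their uniform bound \cite{DP07} concerns powers of elliptic curves. For tori there is the nearly optimal bound of Amoroso and David \cite{AD}. This is the only case of the Bogomolov conjecture that we use.

The proof rests on one inequality: a non-torsion point of small height is rarely close to the origin. We apply it to differences of conjugates of an algebraic function of small height. It follows that the branch divisor of the function is small and that its derivative is almost integral. The first fact produces small divisors and small curves. The second shows that the tangent lines of these curves have small height, which bounds the Faltings height. Good and bad reduction are treated together.

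Several ideas are borrowed. The GVF framework is that of \cite{Hul}, where it is attributed to Hrushovski. Fibres of addition maps were used to produce small subvarieties by Xie and Yuan \cite{XY}. A qualitative reduction to curves and divisors, using exceptional divisors, is carried out in \cite{LLY}. Theta groups enter the case of divisors in \cite{Yam} and \cite{LLY}. Our treatment of $\height(2)$ is a variant of the $p$-adic method of \cite{AD}, and Theorem \ref{thm:sum} follows Debarre and Moonen \cite{DM}. Lemma \ref{lem:exceptional} plays the role of the quantitative Zhang inequality of Mavraki and Yap \cite{MY}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects facts on heights. Section \ref{sec:prox} proves the proximity inequality and its consequences for ramification. Section \ref{sec:curves} bounds the Faltings height in terms of small curves and a small divisor, and Section \ref{sec:abelian} constructs these. Section \ref{sec:proof} treats the torus part and proves the results stated above.

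\section{Preliminaries on heights}\label{sec:prelim}

Until the proof of Theorem \ref{thm:main}, the field $K$ is \emph{standard}: it is $\Qbar$, or $\ov{k(T)}$ with $k$ algebraically closed. We put $\kappa=\height(2)$, which is $\log2$ or $0$. Sums over places carry their usual weights.

\subsection{Conventions}\label{sec:conv}
We assume $d\ge2$. Constants implied by $\ll$ depend only on $n$, and all auxiliary varieties have dimension bounded in terms of $n$. Constants implied by $O(\cdot)$ in an exponent are absolute.

Varieties are integral and stabilizers are reduced. A subvariety $Z$ \emph{generates} a group if $Z-Z$ does. A \emph{coset} is a translate of a connected subgroup. The union of the positive-dimensional cosets in $Z$ is closed, and it is a proper subset if $Z$ has finite stabilizer \cite{Abr}. It is called the Ueno locus.

For a nef adelic line bundle $\ov L$ and an effective $r$-cycle $Z$, write $\deg_LZ=L^r\cdot Z$ and $\adeg_LZ=\ov L^{r+1}\cdot Z$. If $Z$ is a variety on which $L$ is big, Zhang's inequalities (\cite{Zha}, \cite[\S5.3]{YZ}) give
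\begin{equation}\label{eq:zhang}
\frac{\adeg_LZ}{(r+1)\deg_LZ}\le\ess(\ov L|_Z)\le\frac{\adeg_LZ}{\deg_LZ}.
\end{equation}
Products of nef adelic line bundles with an effective cycle or an effective adelic divisor are non-negative.

Let $A$ be an abelian variety of dimension $g$, and put $h^+(A)=\max\{\kappa,\hF(A)\}$. Recall that $\hF(A^\vee)=\hF(A)$. A class $L\in\mathrm{NS}(A)_{\mathbb Q}$ has a symmetric canonically metrized representative $\ov L$, which is nef if $L$ is. We write $\chi(L)=L^g/g!$, and $L\le L'$ if $L'-L$ is nef. The eigenvalues of a nef class $E$ relative to an ample class $L$ are non-negative with sum $gEL^{g-1}/L^g$. Hence
\begin{equation}\label{eq:eigen}
E\le g\,(EL^{g-1}/L^g)\,L .
\end{equation}
On a power of $A$ we write $L$ for the sum of its pullbacks. Then $\phi^*L\ll L$ for every homomorphism $\phi$ given by an integer matrix with entries $\ll1$, and
\[
\adeg_L(Z\times Z')\ll\adeg_LZ\,\deg_LZ'+\deg_LZ\,\adeg_LZ'.
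\]
If $Z$ lies in a coset of an abelian subvariety $B$, we \emph{centre} it by translating it into $B$ by a point of the orthogonal complement of $B$. This does not increase heights.

Let $C\subset A$ be a curve, let $(J,\Theta)$ be the Jacobian of its normalization, and let $M$ be an ample line bundle. Define $\psi_C:A\to J$ by $x\mapsto\phi_M(x)|_C$. We use Matsusaka's trace formula in the following form.
\begin{itemize}
\item[(J)] The eigenvalues of $\psi_C^*\Theta$ relative to $M$ are those of an endomorphism of $A$, and their sum is $M\cdot C$. If $C$ generates $A$, they are positive, so their product is at least $1$.
\end{itemize}

We norm $\Lie A$ by the semiabelian model at finite places and by a polarization at infinite places. The height of $\partial\in\Lie A$ is $\sum_v\log\|\partial\|_v$. Let $\ell(A)$ be the infimum, over all bases of $\Lie A$, of the largest height of a basis vector. Since $\chi\ge1$ for an ample line bundle, Hadamard's inequality gives
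\begin{equation}\label{eq:lie}
\hF(A)-g\,\ell(A)\ll\kappa .
\end{equation}

\subsection{Polarized GVF structures and specialization}

\begin{lemma}\label{lem:net}
Let $\ov H_1,\dots,\ov H_s$ be nef adelic line bundles on a projective variety $W$ of dimension $s$, with $H_1\cdots H_s>0$. There is a generic net $(w_\alpha)$ in $W(K)$ with the following property. For every surjection $\phi:V\to W$ of projective varieties, of relative dimension $e$, and all integrable $\ov N_0,\dots,\ov N_e$ on $V$,
\[
\lim_\alpha\ \ov N_0\cdots\ov N_e\cdot V_{w_\alpha}
=\frac{\ov N_0\cdots\ov N_e\cdot\phi^*\ov H_1\cdots\phi^*\ov H_s}{H_1\cdots H_s}.
\]
\end{lemma}

\begin{proof}
After division by $H_1\cdots H_s$, the polarization defines a GVF structure on $K(W)$ extending that of $K$ \cite[\S2.3]{Hul}. Standard fields are existentially closed \cite{BH,Sza}. So this structure is the limit of a generic net of $K$-points, along which heights of adelic line bundles converge \cite[\S2.5]{Hul}. Apply this to the Deligne pairing of the $\ov N_i$ over a normal birational model of $W$ that flattens $\phi$.
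\end{proof}

For an effective divisor $D$ on $A$ put $w(D)=\adeg_LD/L^g$, where $L$ is ample. This is the mass of $D$ in the canonical GVF structure on $K(A)$. It is independent of $L$ and invariant under pullback by isogenies.

\begin{lemma}\label{lem:bezout}
Suppose $D\le\delta L$. Let $Z$ be an effective cycle of positive dimension and let $\epsilon>0$. For a Zariski dense set of $x\in A(K)$, the cycle $Z'=Z\cdot(x-D)$ satisfies
\[
\deg_LZ'\le\delta\deg_LZ,\qquad \adeg_LZ'\ll\delta\,\adeg_LZ+w(D)\deg_LZ+\epsilon .
\]
In particular, for an abelian subvariety $B$ we can achieve $w((x-D)|_B)\ll w(D)+\epsilon$.
\end{lemma}

\begin{proof}
The cycle $Z'$ is the projection of the fibre over $x$ of the sum map $Z\times D\to A$. By Lemma \ref{lem:net}, its arithmetic degree has a limit $\ll\adeg_L(Z\times D)/L^g$. Now use $\deg_LD\le\delta L^g$.
\end{proof}

\subsection{Comparison with Weil heights}
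By Zarhin's trick, $(A\times A^\vee)^4$ has a principal polarization that restricts to a given polarization of the first factor. This holds in every characteristic \cite[IX.1]{MB}.

\begin{lemma}\label{lem:tate}
\begin{enumerate}
\item If a symmetric line bundle defines a principal polarization of $A$, its non-zero section $\vartheta$ satisfies $\sum_v\log\|\vartheta\|_{v,\sup}\ll h^+(A)$.
\item There is an embedding $\ov G\subset\bbP^N$ with hyperplane class $l(M+\rho)$, where $N,l\ll1$, for which the Weil height on $G(K)$ satisfies $|h-l\hh|\ll\max\{\kappa,h(G)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the estimate of Silverman and Tate for universal families. By Zarhin's trick we may assume $M$ principal; the $Q_i=\phi_M(x_i)$ extend with unchanged heights. After adding a level $3$ or level $4$ structure, all data occur in finitely many families over affine schemes $S$ of finite type over $\mathbb Z$. We may assume that these carry a universal section $\vartheta$ and a universal embedding.

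The canonical metrics define adelic line bundles on the families (\cite[\S6.1]{YZ}, \cite[\S3.1]{Hul}). So they differ from model metrics by at most a fixed multiple of the Green's function of a boundary divisor of $S$, at all places of all standard fields. Both quantities are therefore $\ll\kappa$ plus the Weil height of the moduli point. For the moduli of $A$ this height is $\ll h^+(A)$, by \cite[V.2, V.4]{FC}. For the coordinates $Q_i$, use the abelian case of (2).
\end{proof}

\section{Proximity and ramification}\label{sec:prox}

\subsection{Places of function fields}
A \emph{base} is one of the following.
\begin{itemize}
\item An abelian variety $V$ with an ample class $\ov L_V$, and $\mathfrak g=\Lie V$.
\item The line $V=\bbP^1$ with $\ov L_V=\mathcal O(1)$, carrying the Fubini--Study metric at infinity, and $\mathfrak g=K\cdot u\partial_u$ with $\|u\partial_u\|=1$.
\end{itemize}
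Put $s=\dim V$. The polarization makes each finite Galois extension $F$ of $K(V)$ an adelic curve with Galois invariant measure (\cite[\S2.3]{Hul}, \cite{CLT}). We suppress the choice of a global field of definition. There are two kinds of places. The \emph{horizontal} places extend $\operatorname{ord}_P$ for a prime divisor $P\subset V$. Those above $P$ have total mass $\ov L_V^{s}\cdot P/L_V^{s}$. The \emph{vertical} places above a place $v$ of $K$ extend the points of $V_v^{\mathrm{an}}$, which are distributed according to $c_1(\ov L_V)^s/L_V^s$.

If $Y\to V$ is generically finite and surjective, a morphism $y:Y\to A$ has height
\begin{equation}\label{eq:height}
\hh_L(y)=\frac{y^*\ov L\cdot\ov L_V^{s}\cdot Y}{L_V^{s}\cdot Y}.
\end{equation}
We call $(y^*L\cdot L_V^{s-1}\cdot Y)/(L_V^s\cdot Y)$ its \emph{geometric height}.

We need one property of these places. Let $\partial$ be an element of $\mathfrak g$ over the completed constant field, with $\|\partial\|\le1$.
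\begin{itemize}
\item[(D)] At a horizontal place, $\partial$ preserves the valuation ring of $K(V)$. At almost every non-archimedean vertical place, $|\partial f|\le|f|$ for all $f\in K(V)$.
\end{itemize}
This is clear at horizontal places and at the Gauss point of $\bbP^1$. For abelian $V$ the measure is supported on the skeleton \cite[Corollary 7.3]{Gub}. On the Raynaud extension, a point of the skeleton is a norm $|\sum f_mz^m|=\max|f_m|\varrho^m$. Here the $z_i$ are local toric coordinates, and $|f_m|$ is the supremum norm on a formal affine open subset of the abelian part. The derivation $\partial$ does not increase this supremum norm and $|\partial z_i/z_i|\le1$, which gives (D).

Let $A$ be an abelian variety over $K$. At a non-archimedean place of $F$, the kernel of reduction $A^{00}$ of the semiabelian model is an open unit polydisc with an integral formal group law. At horizontal places we use the constant model. Let $\|x\|$ be the maximum norm of $x$ if $x\in A^{00}$, and $\|x\|=1$ otherwise. Homomorphisms do not increase $\|x\|$. For $0\neq x\in A(F)$ put
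\[
\prox(x)=\int_{\text{non-arch.}}-\log\|x\| .
\]

\subsection{The proximity inequality}

\begin{lemma}\label{lem:prox}
Let $L$ be an ample line bundle on $A$ and let $x\in A(F)$ be non-torsion. If $h^+(A)\le H$ and $\hh_L(x)\le\theta H$ with $0<\theta\le1$, then $\prox(x)\ll\theta^{1/5}H$.
\end{lemma}

\begin{proof}
We use an interpolation determinant. By Zarhin's trick we may assume $L$ principal and symmetric, with section $\vartheta$. Let $m\ge2$, and choose $k$ invertible in $K$ with $3m\le k^2\ll m$. The sections of $L^{k^2}$ separate the points $0,x,\dots,(m-1)x$.

The theta group acts irreducibly on $H^0(A,L^{k^2})$ \cite{Mum}, and its elements of finite order are isometries at all places. So there are translates $\sigma_0,\dots,\sigma_{m-1}$ of $[k]^*\vartheta$, with the same supremum norms as $\vartheta$, such that $\mathcal D=\det(\sigma_j(ix))_{0\le i,j<m}$ is non-zero. By the product formula,
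\[
-\int\log\|\mathcal D\|=k^2\sum_{i<m}i^2\,\hh_L(x)\ll m^4\hh_L(x).
\]

At an archimedean place, $\|\mathcal D\|\le m!\,\|\vartheta\|_{\sup}^m$. At the other places we claim that
\[
\|\mathcal D\|\le\|x\|^{m(m-1)/2}\,\|\vartheta\|_{\sup}^m,
\]
where $\|\vartheta\|_{\sup}=1$ at horizontal places. We may assume $x\in A^{00}$. On $A^{00}$ the canonical metric comes from the cubical extension of $L$, so $L$ has a generator of norm $1$ there. Each $\sigma_j$ becomes a power series with coefficients bounded by $\|\vartheta\|_{\sup}$. Translation by $x$ is an operator $\tau$ on bounded power series with $\|\tau-1\|\le\|x\|$. Row operations replace $\sigma_j(ix)$ by $((\tau-1)^i\sigma_j)(0)$, and the claim follows.

Integrating and using Lemma \ref{lem:tate}(1), we get
\[
\prox(x)\ll m^2\hh_L(x)+\frac{h^+(A)+\kappa\log m}{m}\ll(m^2\theta+m^{-1/2})H.
\]
Take $m=\lceil2\theta^{-2/5}\rceil$.
\end{proof}

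\subsection{Branch divisors and derivatives}
A point $y\in A(F)$ has a derivative $dy:\mathfrak g\otimes F\to\Lie A\otimes F$. It can be large only where $y$ is close to one of its conjugates.

\begin{lemma}\label{lem:local}
At almost every non-archimedean place, $\|dy\|\prod_{y'\ne y}\|y-y'\|\le1$, where $y'$ runs over the conjugates of $y$ over $K(V)$.
\end{lemma}

\begin{proof}
Consider a vertical place above $v$. Let $\mathcal H$ be the completion of $\mathbb C_v(V)$ and let $\|\partial\|\le1$. Lift $y$ to a point $\tilde y\in E(\mathcal H(y))$ of the Raynaud extension $E$ of $A$.

Choose local toric coordinates on $E$, and \'etale coordinates on the model of its abelian part that are units at $\tilde y$. Together they give functions $z_1,\dots,z_g$, defined over $\mathbb C_v$, such that the $z_i/z_i(\tilde y)-1$ identify $\tilde y+E^{00}$ with the open unit polydisc. Write $z_i$ for $z_i(\tilde y)$.

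Let $\Gamma$ be the group of $\sigma\in\operatorname{Gal}(\mathcal H^{\mathrm{sep}}/\mathcal H)$ with $\sigma y-y\in A^{00}$. For such $\sigma$ we have $\sigma\tilde y-\tilde y\in E^{00}$, because $\sigma$ preserves the tropicalization. Thus
\[
\|dy(\partial)\|=\max_i|\partial z_i/z_i|,\qquad \|\sigma y-y\|=\max_i|\sigma z_i/z_i-1|\quad(\sigma\in\Gamma).
\]
The group $\Gamma$ contains the wild inertia group, so its fixed field $\mathcal H'$ is tame over $\mathcal H$. The inequality $|\partial f|\le|f|$ passes to unramified extensions and to radical extensions of degree prime to the residue characteristic. Hence it holds on $\mathcal H'$.

Given $\varrho<1$, choose $c_i\in\mathbb C_v$ with $\varrho\le|c_iz_i|\le1$ and put $z=\sum c_iz_i$. The residue field is infinite, so we can arrange that there is no cancellation in $\partial z$ or in the finitely many differences $\sigma z-z$. The minimal polynomial $P$ of $z$ over $\mathcal H'$ has integral coefficients. Differentiating $P(z)=0$ gives $|P'(z)\,\partial z|\le1$. Letting $\varrho\to1$ proves the inequality with the product restricted to $\Gamma y$. The remaining factors are at most $1$.

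At a horizontal place take $E=A$ and $c_i\in K^\times$. Then $\Gamma$ contains the whole inertia group, so $\partial$ preserves the valuation ring of $\mathcal H'$. The same argument applies.
\end{proof}

\begin{proposition}\label{prop:key}
Let $y$ be a point of $A$ that is separable of degree $N$ over $K(V)$. Let $\psi:A\to A''$ be a homomorphism with finite kernel and let $M''$ be an ample line bundle on $A''$. Assume that $h^+(A'')\le H$ and $\hh_{M''}(\psi y)\le\theta H$, with $0<\theta\le1$.
\begin{enumerate}
\item If $V$ is abelian, the reduced branch divisor $\mathcal B$ of $K(V)(y)/K(V)$ satisfies $w(\mathcal B)\ll N^4\theta^{1/5}H$.
\item If no two distinct conjugates of $y$ differ by a point of $A(K)$, then $\int_{\text{non-arch.}}\log^+\|dy\|\ll N\theta^{1/5}H$.
\item We have $\int_{\text{arch.}}\log^+\|dy\|\ll\kappa\log(2+\gamma)$, where $\gamma$ is the geometric height of $y$ for the polarization that norms $\Lie A$.
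\end{enumerate}
\end{proposition}

\begin{proof}
Conjugates have equal heights. If $y-y'\notin A(K)$, then $\psi(y-y')$ is non-torsion, and Lemma \ref{lem:prox} gives $\prox(y-y')\ll\theta^{1/5}H$. Together with Lemma \ref{lem:local} this proves (2).

Let $P$ be a component of $\mathcal B$. At each place of the Galois closure above $P$, inertia moves some conjugate of $y$. By symmetry it moves $y$ itself at a proportion at least $1/N$ of these places. There $y$ has the same reduction as some $y'\ne y$. Hence $y-y'\notin A(K)$ and $-\log\|y-y'\|\ge N^{-2}$. So $w(\mathcal B)\le N^3\sum\prox(y-y')$, summed over the non-constant differences. This proves (1).

At an archimedean place, $\|dy\|^2$ is $\ll$ the trace of the pulled back K\"ahler form with respect to $c_1(\ov L_V)$. The mean of this trace is $s\gamma$, so (3) follows from Jensen's inequality.
\end{proof}

\section{Small curves and the Faltings height}\label{sec:curves}

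\subsection{Statement}
Let $M$ be an ample line bundle on an abelian variety $A$ of dimension $g$, and let $\Delta\ge2$. Define $H_0(A,M,\Delta)$ as the infimum of $h^+(A'')$ over all isogenies $\psi:A\to A''$ such that $\psi^*M''\le81g\Delta^5M$ for some ample line bundle $M''$.

\begin{proposition}\label{prop:curves}
Let $D$ be an ample effective divisor on $A$, of class $M$. Let $C_1,\dots,C_k$ be curves that are not cosets and together generate $A$, with $M\cdot C_j\le\Delta$. Let $\zeta>0$ and $R\ge\Delta$, and put $H=H_0(A,M,\Delta)+\zeta$ and $\theta=\zeta/H$. Assume that
\[
w(D)\le R\,\theta^{1/5}H,\qquad\adeg_MC_j\le R\,\theta^{1/5}H .
\]
Then there is an isogeny $A'\to A$ of degree $\ll\Delta^{5g}\chi(M)$ with $h^+(A')\ll R^{O(1)}\zeta$ and $\ell(A')\ll R^{O(1)}\zeta$.
\end{proposition}

\subsection{Proof}
Call a quantity \emph{bounded} if it is $\ll R^{O(1)}$, and \emph{small} if it is $\ll R^{O(1)}\theta^cH$ for an absolute $c>0$. Fix $\psi$ as in the definition of $H_0$, with $h^+(A'')\le H$. We always apply Proposition \ref{prop:key} with $H$ multiplied by a bounded factor. Archimedean norms come from pullbacks of $M$. We may assume $k\le g$.

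\medskip\noindent\emph{Step 1: normalizing the curves.}
Let $C$ be one of the curves. Its geometric genus lies between $2$ and $9\Delta^2$. Its stabilizer acts freely on the normalization, so has order $s\le9\Delta^2$. The curve $[s]C$ has trivial stabilizer. Indeed, if $sx$ stabilizes it, then $C+x=C+\tau$ with $s\tau=0$, whence $sx=0$. Replace $C$ by $[s]C$. Then $M\cdot C\le81\Delta^5$ and $\adeg_MC$ is small.

Let $A_C$ be the quotient of the Jacobian $J$ by the largest abelian subvariety killed by $J\to A$. After centring, $C$ lifts birationally to $A_C$. The lift has trivial stabilizer. Its tangent lines span $\Lie A_C$, since $J\to A_C$ is smooth. By Lemma \ref{lem:bezout}, some $x-D$ pulls back to an ample divisor on $A_C$ with small $w$.

In Steps 2--4 we write $A$, $C$, $D$, $M$, $g$ for these new data, and prove that $\kappa$ and $\ell(A)$ are small.

\medskip\noindent\emph{Step 2: derivatives.}
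Let $y$ be a generic point of $C$, separable over a base. Two distinct conjugates of $y$ cannot differ by a constant, because $C$ has trivial stabilizer. So Proposition \ref{prop:key}(2) gives the following.
\begin{itemize}
\item[($*$)] If $y$ has bounded degree and small height, then the non-archimedean integral of $\log^+\|dy\|$ is small.
\end{itemize}

A component $P$ of $D$ satisfies $\deg_MP\le M^g$ and $\adeg_MP\le w(D)M^g$. Let $b\le2$, let $Y$ be a product of $b$ copies of $C$ and $b$ components of $D$, and let $Y\to A^b$ be a surjection given by an integer matrix with entries $\ll1$. By \S\ref{sec:conv} and \eqref{eq:height}, the generic point of $Y$ has bounded degree, bounded geometric height and small height over the base $A^b$.

The sum map $C\times P\to A$, $(x,z)\mapsto x+z$, is generically \'etale, since the tangent lines of $C$ span $\Lie A$. Let $\xi$ span $T_xC$ and let $\nu$ span the conormal line of $P$ at $z$. The derivative $dx$ is the projector
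\[
\Pi=\xi\otimes\nu/\nu(\xi).
\]
If $K=\Qbar$, use the map $2(x+z)$ instead. Then $dx=\Pi/2$ has norm at least $|2|^{-1}$ at the $2$-adic places, and ($*$) shows that $\log2$ is small. So $\kappa$ is small in all cases. By Proposition \ref{prop:key}(3), ($*$) now holds for the integral over all places, provided that the geometric height is bounded.

\medskip\noindent\emph{Step 3: two conormal directions.}
Suppose that $D$ has components $P,P'$, possibly equal, whose conormals $\nu,\nu'$ at independent general points are not proportional. On $Y=C\times P\times C\times P'$ consider the rational function
\[
u=\operatorname{tr}(\Pi\Pi')=\frac{\nu'(\xi)\,\nu(\xi')}{\nu(\xi)\,\nu'(\xi')}.
\]
We have $|u|\le\|\Pi\|\,\|\Pi'\|$ at every place. So $u$ has small height over the base $A^2$.

On the graph of $u$, let $\ov U$ be the pullback of $\ov L_{\bbP^1}$. By Lemma \ref{lem:net}, $\ess(\ov M+\ov U)$ is small. After normalizing $C$, the function $u$ is a ratio of two sections of $K_C\boxtimes\mathcal O(P)\boxtimes K_C\boxtimes\mathcal O(P')$. Hence $U\cdot M^{2g-1}/\deg_MY$ is bounded. Since $U^2=0$, so is $\deg_{M+U}Y/\deg_MY$. By \eqref{eq:zhang}, $\adeg_{M+U}Y/\deg_MY$ is small.

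Apply Lemma \ref{lem:net} to the projection onto the last three factors. We obtain a general fibre $C$ on which $\ov U\cdot\ov M$ is small. On this fibre $u$ is a non-constant function of degree at most $\deg K_C$. After extracting $p$-th roots we may assume it separable.

Now take $u:C\dashrightarrow\bbP^1$ as the map to the base. By \eqref{eq:height}, the generic point $x$ of $C$ has small height. By ($*$), the non-zero vector $dx(u\partial_u)\in T_xC$ has small height. Lemma \ref{lem:net} gives infinitely many $K$-points of $C$ whose tangent lines have small height. These lines span $\Lie A$, so $\ell(A)$ is small.

\medskip\noindent\emph{Step 4: one conormal direction.}
Otherwise, a single non-zero invariant form $\nu$ vanishes on all components of $D$. Since $C+C$ is a surface and $D$ is ample, there are components with $P\cdot P'\cdot(C+C)>0$. Then
\[
C\times C\times P\times P'\to A^2,\qquad(x,x',z,z')\mapsto(x+x'+z,\ x+x'+z')
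\]
is generically finite and surjective. It pulls back the form $(\nu,-\nu)$ to $0$. Thus $K$ has characteristic $p$ and, by symmetry in $x$ and $x'$, the point $x$ is inseparable over $K(A^2)$.

Let $q\ge p$ be the least power of $p$ for which the Frobenius image $y\in C^{(q)}$ of $x$ is separable. Then $q$ is bounded, and $dy\ne0$ by minimality. The twist multiplies all heights by $q$, so ($*$) applies to $y$.

Given a basis of $\Lie A$, one of the resulting basis vectors of $\Lie A^2$ has non-zero image under $dy$, and this image spans $T_yC^{(q)}$. Specializing as in Step 3, we find that $\ell(A^{(q)})-\ell(A)$ is small. Frobenius is an automorphism of $K$ that multiplies heights by $q$, so $\ell(A^{(q)})=q\,\ell(A)$. Hence $\ell(A)$ is small.

\medskip\noindent\emph{Step 5: conclusion.}
Return to the original $A$. Let $A'$ be the quotient of $\prod_jA_{C_j}$ by the largest abelian subvariety killed by the map to $A$. Then $\iota:A'\to A$ is an isogeny, and the images of the $\Lie A_{C_j}$ span $\Lie A'$. So $\ell(A')$ is small, and by \eqref{eq:lie} so is $h^+(A')$.

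The dual $A'^\vee$ embeds in the product of the Jacobians. Let $M''$ be the restriction of the principal polarization, and put $\psi_0=\iota^\vee\circ\phi_M:A\to A'^\vee$. By (J),
\[
\psi_0^*M''=\sum_j\psi_{C_j}^*\Theta\le81g\Delta^5M .
\]
This gives $\deg\iota\le\deg\psi_0\ll\Delta^{5g}\chi(M)$. It also gives $H_0\le h^+(A'^\vee)=h^+(A')$. Therefore $H=H_0+\theta H$ is small, which means that $\theta^{-1}$ is bounded. Every small quantity is then $\ll R^{O(1)}\zeta$. \qed

\section{Subvarieties of abelian varieties}\label{sec:abelian}

\subsection{Sums of subvarieties}
The next statement is classical in characteristic $0$. Its deduction from the theory of perverse sheaves follows \cite{DM}.

\begin{theorem}\label{thm:sum}
Let $Z,Z'$ be subvarieties of an abelian variety. If $Z+Z'$ has finite stabilizer, then $\dim(Z+Z')=\dim Z+\dim Z'$.
\end{theorem}

\begin{proof}
A counterexample specializes to one over $\ov{\mathbb F}_p$. There we use two results of Weissauer \cite{Wei} on perverse sheaves that are defined over a finite field. First, given finitely many of them, their twists by a suitable character have cohomology only in degree $0$. Second, a simple one with Euler characteristic $0$ is invariant under a non-zero abelian subvariety.

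Suppose that the sum map has generic fibre dimension $e>0$. By the decomposition theorem, the convolution $\mathrm{IC}_Z*\mathrm{IC}_{Z'}$ has a summand $\mathcal P[e]$, with $\mathcal P$ simple perverse of support $Z+Z'$. By the K\"unneth formula, the twisted cohomology of the convolution lies in degree $0$. That of $\mathcal P[e]$ lies in degree $-e$, so it vanishes. Hence $\mathcal P$ has Euler characteristic $0$, and $Z+Z'$ has infinite stabilizer.
\end{proof}

For a subvariety $Z\subset A$ and an abelian subvariety $B$, let $Z/B$ be the image of $Z$ in $A/B$, and put $f_Z(B)=\dim Z-\dim Z/B$. For $0\le b\le a$ let $v_j=(1,j,\dots,j^{b-1})\in\mathbb Z^b$, and define
\[
\phi_{a,b}:A^a\to A^b,\qquad(x_j)\mapsto\sum_{j=1}^ax_j\otimes v_j .
\]

\begin{lemma}\label{lem:fibres}
Let $Z_1,\dots,Z_a$ be subvarieties with the same function $f=f_{Z_j}$, and let $S=\phi_{a,b}(\prod Z_j)$. The generic fibre of $\prod Z_j\to S$ has dimension
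\[
\max_B\,\bigl(af(B)-b\dim B\bigr).
\]
If $B$ attains the maximum, then $B^b$ stabilizes $S$. The largest such $B$ is the identity component of $\{x\mid x\otimes v_1\in\Stab S\}$.
\end{lemma}

\begin{proof}
Put $r=\dim Z_j$. For every $B$ we have $\dim S\le a(r-f(B))+b\dim B$, and equality implies that $B^b$ stabilizes $S$.

Let $\Sigma$ be the identity component of $\Stab S$, and $B^{(j)}$ that of $\{x\mid x\otimes v_j\in\Sigma\}$. Theorem \ref{thm:sum}, applied repeatedly in $A^b/\Sigma$, gives $ar-\dim S=\sum_jf(B^{(j)})-\dim\Sigma$. Any $b$ of the $v_j$ are linearly independent, so $\dim\Sigma\ge\frac ba\sum_j\dim B^{(j)}$. Thus $ar-\dim S$ is at most the average of the numbers $af(B^{(j)})-b\dim B^{(j)}$. It therefore equals the maximum, and every $B^{(j)}$ attains it.
\end{proof}

\subsection{The slope filtration}\label{sec:slopes}
Let $A$ have dimension $g\le 2n$ and carry an ample line bundle $M$. Let $Y\subset A$ generate $A$, with $\deg_MY\le d$ and $\ess(\ov M|_Y)<\zeta$. We allow $Y$ to have infinite stabilizer.

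Transcendence degree is submodular, so $f=f_Y$ is supermodular. It therefore has a Harder--Narasimhan filtration $0=B_0\subset\dots\subset B_k=A$. Put
\[
A_i=B_i/B_{i-1},\quad g_i=\dim A_i,\quad r_i=f(B_i)-f(B_{i-1}),\quad\mu_i=r_i/g_i=b_i/a_i,
\]
with the last fraction in lowest terms. Then $B_{i-1}$ and $B_i$ are the smallest and the largest subgroup that maximize $f(B)-\mu_i\dim B$. We have $1\ge\mu_1>\dots>\mu_k$, and $\mu_k>0$ because $Y$ generates $A$. If $\mu_1=1$, then $B_1$ stabilizes $Y$.

Decompose $M=M_1+\dots+M_k$ orthogonally. Each $M_i$ is a nef rational class that comes from $A/B_{i-1}$ and restricts to an ample class $L_i$ on $A_i$. With $\chi_i=\chi(L_i)$ we have $\chi(M|_{B_i})=\chi_1\cdots\chi_i\ge1$.

A \emph{slice} in $A_i$ is a centred component of a general fibre of $Y/B_{i-1}\to Y/B_i$. Slices are algebraically equivalent to each other, and $f_Z$ depends only on the numerical class of $Z$. So all slices $Z$ have the same degree $d_i=\deg_{L_i}Z$ and the same function $f_Z$. This function is induced by $f$, whence
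\begin{equation}\label{eq:semistable}
f_Z(B)\le\mu_i\dim B\qquad\text{for all }B\subset A_i.
\end{equation}

\begin{lemma}\label{lem:slices}
Put $\nu_i=d_i\chi_i^{-\mu_i}$.
\begin{enumerate}
\item We have $\nu_i\ll d$, $\chi_i\ll d^{a_ig}$ and $\chi(M)\ll d^g$.
\item The slices with $\adeg_{L_i}Z\ll d\,d_i\,\zeta$ are Zariski dense in $Y/B_{i-1}$.
\item For $0\le i<k$ there is an ample line bundle $E_i$ on $A/B_i$ whose pullback to $A$ is $\ll d^gM$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:semistable} and Lemma \ref{lem:fibres}, $Z^{a_i}\to A_i^{b_i}$ is generically finite and surjective. Hence $\chi_i^{b_i}\ll d_i^{a_i}$, that is, $\nu_i\gg1$. With $\mu_{k+1}=0$ we have
\[
d\ge M_1^{r_1}\cdots M_k^{r_k}\cdot Y\ge\prod_id_i=\prod_i\nu_i\prod_i\chi(M|_{B_i})^{\mu_i-\mu_{i+1}}.
\]
All factors on the right are $\gg1$, so each of them is $\ll d$, and $\prod d_i\gg1$. It remains to note that $\mu_i-\mu_{i+1}\ge1/(a_ig)$, $\mu_k\ge1/g$ and $\chi_i\le\chi(M|_{B_i})$.

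(2) Let $d'$ be the degree of $Y/B_{i-1}$ for $M_i+\dots+M_k$. Then $d'\prod_{j<i}d_j\le d$, and the arithmetic degree of $Y/B_{i-1}$ is $\ll d'\zeta$ by \eqref{eq:zhang}. Apply Lemma \ref{lem:net} to $Y/B_i$, polarized by $\prod_{j>i}\ov M_j^{r_j}$. Along the net, the ratio $\adeg_{M_i}/\deg_{M_i}$ of the fibre has a limit
\[
\ll d'\zeta\Big/\prod_{j\ge i}d_j\le d\zeta\Big/\prod_jd_j\ll d\zeta.
\]
Each fibre has a component whose ratio is no larger than its own.

(3) Take $E_0=M$. For $0<i<k$ write $a=a_i$, $b=b_i$ and $S=\phi_{a,b}(Y^a)$. By Lemma \ref{lem:fibres}, $S\neq A^b$. Let $W\subset A^b$ be a complete intersection of $\dim S+1$ members of $|3M|$. The Pontryagin product $E=[S]*[W]$ is an effective divisor, and $E\ll d^aM$ by \eqref{eq:eigen}.

It is stable under the identity component $\Sigma$ of $\Stab S$. If a curve $\Gamma$ has $E\cdot\Gamma=0$, then $[S]*[\Gamma]=0$, so $\Gamma-\Gamma\subset\Sigma$. Thus $E$ descends to an ample divisor on $A^b/\Sigma$. By Lemma \ref{lem:fibres}, $x\mapsto x\otimes v_1$ induces a finite map $A/B_i\to A^b/\Sigma$. Let $E_i$ be the pullback.
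\end{proof}

\subsection{Pieces of slope less than one}

\begin{proposition}\label{prop:piece}
If $\mu_i<1$, there is an isogeny $A_i'\to A_i$ of degree $\ll d^{O(n)g_i}\chi_i$ with $h^+(A_i')\ll d^{O(n)}\zeta$. In particular, $\kappa\ll d^{O(n)}\zeta$ if $Y\ne A$.
\end{proposition}

\begin{proof}
Write $a=a_i$, $b=b_i$, $L=L_i$ and $Y_1=Y/B_{i-1}$. Choose slices $Z_1,\dots,Z_a$ as in Lemma \ref{lem:slices}(2), such that $W=\prod Z_j$ passes through a general point of $Y_1^a$ before centring. The map $\phi_{a,b}:W\to A_i^b$ is generically finite of degree $N\ll\nu_i^a\ll d^a$. Let $W^s$ be the normalization of $A_i^b$ in the separable part of this field extension, and let $\mathcal B$ be its reduced branch divisor. Let $q\le N$ be the inseparable degree. Then $K(W^s)$ is generated over $K(A_i^b)$ by the Frobenius image $y\in W^{(q)}$ of the generic point of $W$.

\medskip\noindent\emph{Step 1: $\mathcal B$ is ample.}
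Otherwise $\mathcal B$ is stable under a non-zero abelian subvariety, a general coset of which misses $\mathcal B$. By purity and the theorem of Serre and Lang, the preimage of such a coset in $W^s$ is a union of abelian varieties. Their images under the generically finite map $W^s\dashrightarrow W^{(q)}$ are cosets of positive dimension, and they are dense in $W^{(q)}$. But each $Z_j$ has finite stabilizer by \eqref{eq:semistable}, which is a contradiction.

\medskip\noindent\emph{Step 2: $\mathcal B\le\delta L$ with $1\le\delta\ll d^{2a}$.}
As $L$ is only a rational class, we argue in $A^b$. Put $S=\phi_{a,b}(Y^a)$, $s=\dim S$ and $S_1=S/B_{i-1}^b$. By Lemma \ref{lem:fibres}, $S$ is stable under $B_i^b$ and $Y_1^a\to S_1$ is generically finite. Let $S_1'$ be the normalization of $S_1$ in the separable part of this extension. The map $S\to S_1$ is smooth with connected fibres, so $S'=S_1'\times_{S_1}S$ is a normal variety.

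Let $V\subset Y^a$ be a general complete intersection of dimension $s$, cut out by members of $|3M|$. It is irreducible and dominates $S$. Hence it dominates $Y_1^a$, and $K(S')\subset K(V)$.

Choose a finite, generically \'etale linear projection $S\to\bbP^s$ for the embedding by $3M$. Choose a ratio $z$ of sections of $3M$ that separates the points of the geometric generic fibre of $V\to\bbP^s$. The irreducible equation of $z$ over $K[\mathbb A^s]$ has degree $\ll d^a$. It is a separable polynomial in a power of $z$, and that power generates the separable closure of $K(\bbP^s)$ in $K(V)$. Outside its discriminant, its leading coefficient and the hyperplane at infinity, $S'$ is therefore \'etale over $\bbP^s$. So $S'\to S$ is \'etale over the smooth locus of $S$, outside a divisor $\mathcal Z$ that is cut out by a section of $eM$ with $e\ll d^{2a}$.

Before centring, $W$ maps onto a general coset $T_1\subset S_1$ of $A_i^b$. Its preimage $T\subset S$ is a coset of $B_i^b$. It lies in the smooth locus and is not contained in $\mathcal Z$. The map $Y_1^a\dashrightarrow S_1'$ is radicial on a dense open set, so $W^s$ is birational to a component of $S_1'|_{T_1}$. Hence the pullback of $\mathcal B$ under the smooth map $T\to T_1$ is contained in $\mathcal Z\cap T$. Its class is thus at most $eM$. Restricting to the orthogonal complement of $B_{i-1}^b$ proves the claim.

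\medskip\noindent\emph{Step 3: a small divisor.}
Let $M_D\le\delta L$ be the restriction of the class of $\mathcal B$ to the first factor $A_i$. Let $\Delta$ be $d^{4g}$ times a sufficiently large constant depending on $n$. Put $H=H_0(A_i,M_D,\Delta)+\zeta$ and $\theta=\zeta/H$.

By \eqref{eq:height}, the generic point of $W$ has $L$-height $\ll\adeg_LW/\chi_i^b\ll d^{a+1}\zeta$. Apply Proposition \ref{prop:key}(1) to $y$, using on each factor the Frobenius twist of an isogeny from the definition of $H_0$. This gives $w(\mathcal B)\ll d^{O(n)}\theta^{1/5}H$. By Lemma \ref{lem:bezout}, there is an effective divisor $D$ on $A_i$ of class $M_D$ for which $w(D)$ obeys the same bound.

\medskip\noindent\emph{Step 4: small curves.}
Choose $0\le b'<a'<a$ with $a'b-b'a=1$. Put $m=g_i/a=a'r_i-b'g_i$ and $Z=Z_1$. By \eqref{eq:semistable},
\begin{equation}\label{eq:excess}
a'f_Z(B)-b'\dim B\le(\dim B)/a .
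\end{equation}
So $\phi_{a',b'}:Z^{a'}\to A_i^{b'}$ is surjective, with generic fibre dimension $m$. Lemmas \ref{lem:net} and \ref{lem:slices} give a general fibre $U$ with
\[
\deg_LU\ll d_i^{a'}\chi_i^{-b'}=\nu_i^{a'}\chi_i^{1/a}\ll d^{2g},\qquad\adeg_LU\ll d^{2g+1}\zeta .
\]

Apply Lemma \ref{lem:bezout} $m-1$ times to $U$ and the sum of the pullbacks of $D$. The result is a $1$-cycle $\Gamma$ with
\[
\deg_{M_D}\Gamma\le\delta^m\deg_LU\ll d^{2am+2g}\le d^{4g},\qquad\adeg_{M_D}\Gamma\ll d^{O(n)}\theta^{1/5}H .
\]
Let the $C_j\subset Z$ be the non-constant projections of the components of $\Gamma$. All choices were general, so no $C_j$ lies in the Ueno locus of $Z$. In particular, no $C_j$ is a coset.

Suppose that the $C_j$ generate a proper abelian subvariety $B$. Since $D$ is ample, the components of $U$ then lie in cosets of $B^{a'}$. This is a numerical condition, so it holds for all general fibres. Hence $\phi_{a',b'}$ still has fibre dimension $m$ on a general product of components of fibres of $Z\to Z/B$. But Lemma \ref{lem:fibres}, applied in $B$, and \eqref{eq:excess} bound this dimension by $(\dim B)/a<m$. So the $C_j$ generate $A_i$.

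Proposition \ref{prop:curves} now applies with $R\ll d^{O(n)}$. The bound on the degree follows from $\chi(M_D)\le\delta^{g_i}\chi_i$.
\end{proof}

\section{Proof of the new gap principle}\label{sec:proof}

Let $X\subset G$ be as in Theorem \ref{thm:main}, over a standard field. Fix $\zeta>\ess(X)$, where the essential minimum is taken for $\hh$. Put $g=\dim A$ and $\eta=\sum_i\hh(Q_i)$. The closure $Y$ of $\pi(X)$ satisfies the hypotheses of \S\ref{sec:slopes}. Let $r$ be its dimension. We bound $\eta$, $\kappa$ and the Faltings height in turn.

\subsection{The extension classes}\label{sec:ext}
Assume $t\ge1$. Let $z_i$ be the tautological section of $\pi^*Q_i$ on $G$, so that $h_\rho=\sum_i\sum_v|\log\|z_i\|_v|$. We use multi-indices $Q^m$ and $z^m$.

The generic fibre of $X\to Y$ has dimension $e<t$. Choose $e$ coordinates $z_i$ that are algebraically independent on it. Each remaining $z_j$ is tied to these by an irreducible equation
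\[
P_j=\sum_mc_mz^m=0,
\]
where $c_m$ is a rational section of $Q^{-m}$ on $Y$. This equation defines the image $X_j$ of $\ov X$ in the corresponding $(\bbP^1)^{e+1}$-bundle over $Y$. We have $\deg X_j\le d$, so $P_j$ has degree at most $d$ in each variable.

Over the generic point of $Y$, the variety $X$ is a component of $\bigcap_j\{P_j=0\}$. So no non-trivial connected subgroup of $G$ preserves all these hypersurfaces. In particular, the differences $m'-m$ of exponents that occur in a common $P_j$ span $\mathbb Q^t$. Let $\mathcal S$ be the set of the corresponding rational sections $s=c_m/c_{m'}$ of $Q^{m'-m}$.

For an integer $\Lambda\ge1$ put $\zeta_\Lambda=\Lambda\zeta+\eta/\Lambda$. Let $(y_\alpha)$ be the net of Lemma \ref{lem:net} for $Y$ and $\ov M^r$.

\begin{lemma}\label{lem:toric}
For large $\alpha$, every component of the fibre of $X_j$ over $y_\alpha$ has essential minimum $\ll d\zeta_\Lambda$ for $h_\rho$.
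\end{lemma}

\begin{proof}
For $Q\in A^\vee(K)$ and $\epsilon\in\mathbb Q$, the class
\begin{equation}\label{eq:translate}
\ov M+\epsilon\ov Q+\epsilon^2\hh(Q)
\end{equation}
is a translate of $\ov M$, hence nef. The divisor $\ov\rho$ is a maximum of divisors of class $\ov Q^m$, where the entries of $m$ have absolute value at most $1$. Maxima of nef divisors are nef \cite[\S2.2]{Hul}. So $\ov N=\ov\rho+\Lambda\ov M+t\eta/\Lambda$ is nef.

On $X_j$, the class $\ov N+\Lambda\ov M$ has degree $\ll\Lambda^rd$ and essential minimum $\ll\zeta_\Lambda$. By \eqref{eq:zhang}, $\ov N^{e+1}\ov M^r\cdot X_j\ll d\zeta_\Lambda$. Apply Lemma \ref{lem:net}, and then \eqref{eq:zhang} to each component.
\end{proof}

Assume now also $g\ge1$. For $s\in\mathcal S$, write $\widehat{\cdiv}\,s=\ov E_0-\ov E_\infty$ on the closure of its graph, where $\ov E_0$ and $\ov E_\infty$ are the positive and negative parts. Put $\ov E_s=\ov E_0+\ov E_\infty$.

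\begin{lemma}\label{lem:sections}
We have $E_s\cdot M^{r-1}\le2d$ and $\ov E_s\cdot\ov M^r/\deg_MY\ll d^2(\zeta_\Lambda+\kappa)$.
\end{lemma}

\begin{proof}
Work over the normalization of $Y$ and put $\mathcal R=\min_m\cdiv c_m$. The divisor of $P_j$ is $X_j+\pi^*\mathcal R$ plus boundary components. The boundary components have intersection $0$ with $\rho^{e+1}M^{r-1}$, because the $Q_i$ are numerically trivial. Hence $-\deg_M\mathcal R\le d$. Each effective divisor $\cdiv c_m-\mathcal R$ has degree $-\deg_M\mathcal R$, and the first bound follows.

Let $y=y_\alpha$, and choose $z\in X_{j,y}$ off the boundary with $h_\rho(z)\ll d\zeta_\Lambda$. The components of the hypersurface $X_{j,y}-z\subset\Gm^{e+1}$ have essential minimum $\ll d\zeta_\Lambda$. By \eqref{eq:zhang}, the global logarithmic Mahler measure of its equation is $\ll d^2\zeta_\Lambda$. The coefficient vector $(c_m(y)z^m)_m$ therefore has Weil height $\ll d^2\zeta_\Lambda+d\kappa$ \cite[\S1.6]{BG}. This gives $\sum_v|\log\|s(y)\|_v|\ll d^2(\zeta_\Lambda+\kappa)$. Pass to the limit.
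\end{proof}

\begin{proposition}\label{prop:eta}
We have $\eta\ll d^{4n}(\zeta+\kappa)$.
\end{proposition}

\begin{proof}
Let $s\in\mathcal S$ be a section of $Q$. Let $\Gamma\subset Y$ be a general complete intersection curve for $|3M|$. It generates $A$ and has degree $\ll d$. Since $\ov Q$ is flat, the Faltings--Hriljac formula and (J) give
\[
-3^{r-1}\,\ov Q^2\,\ov M^{r-1}\cdot Y=-\ov Q^2\cdot\Gamma=2\hh_\Theta(Q|_\Gamma)\gg d^{1-g}\hh(Q).
\]
Intersect $\ov E_0\ov M^{r-1}$ with \eqref{eq:translate}, and $\ov E_\infty\ov M^{r-1}$ with \eqref{eq:translate} for $-\epsilon$. Adding the results, we get
\[
0\le\ov E_s\ov M^r+\epsilon\,\ov Q^2\,\ov M^{r-1}\cdot Y+2d\epsilon^2\hh(Q).
\]
Take for $\epsilon$ a small multiple of $d^{-g}$. Then $\hh(Q)\ll d^{2g-1}\ov E_s\ov M^r\ll d^{2g+2}(\zeta_\Lambda+\kappa)$.

The vectors $m'-m$ span $\mathbb Q^t$ and have entries of size at most $d$. By Cramer's rule, $\eta\ll d^{2n}(\Lambda\zeta+\eta/\Lambda+\kappa)$. Take for $\Lambda$ a large multiple of $d^{2n}$.
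\end{proof}

If $t=0$ or $g=0$, the proposition holds because $\eta=0$.

\subsection{The archimedean term}

\begin{proposition}\label{prop:kappa}
We have $\kappa\ll d^{O(n)}\zeta$.
\end{proposition}

\begin{proof}
We may assume $K=\Qbar$. By Proposition \ref{prop:piece} we may assume $Y=A$, so that $t\ge1$. It suffices to show that $1\ll d^{O(n)}\zeta_\Lambda$ for every $\Lambda$. Proposition \ref{prop:eta} then allows us to absorb $\eta/\Lambda$ with some $\Lambda\ll d^{O(n)}$.

Suppose $e\ge1$, which includes the case $g=0$. A general fibre of $X$ is not contained in the Ueno locus. So, for some $j$, the fibre of $X_j$ over $y_\alpha$ has a component that is not a coset. Translate it into the torus by one of its small points. By \cite{AD}, an irreducible hypersurface of degree $\ll d$ in a torus that is not a coset has essential minimum $\gg d^{-2}$. Lemma \ref{lem:toric} gives $1\ll d^3\zeta_\Lambda$.

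Suppose $e=0$. Write $P_1=c_0+\dots+c_kz_1^k$ and $s=c_0/c_k$. Up to sign, $s$ is the product of the roots. By Lemma \ref{lem:toric}, $\sum_v|\log\|s(y_\alpha)\|_v|\ll d^2\zeta_\Lambda$.

If the function $z_1^k/s$ on $X_1$ is non-constant, call it $u$. Otherwise $\cdiv s\ne0$, since $X_1$ is not a coset. In that case put $u=s(y+\tau)/s(y)$ for a general torsion point $\tau$, using an isometry $\tau^*\ov Q_1\cong\ov Q_1$. In both cases $u$ is non-constant, has polar divisor of $M$-degree $\ll d^2$, and has height $\ll d^2\zeta_\Lambda$ over the base $A$.

Apply Lemma \ref{lem:net} to $u(x)/u(x'):X_1^2\dashrightarrow\bbP^1$, with the canonical metric on $\mathcal O(1)$. We obtain a general fibre whose image in $A^2$ is a divisor of degree $\ll d^3$ and arithmetic degree $\ll d^4\zeta_\Lambda$.

Its components are not cosets. Otherwise the components of all general fibres would be cosets of one subgroup, and $d\log u(x)-d\log u(x')$ would be a rational function times an invariant form. This function would depend only on $x$ and only on $x'$. It would be constant, and $d\log u$ would have no poles, which is absurd.

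A component is therefore a proper subvariety that generates $A^2$, and its essential minimum is $\ll d^4\zeta_\Lambda$. Proposition \ref{prop:piece} applied to it finishes the proof.
\end{proof}

\subsection{The Faltings height}

\begin{proposition}\label{prop:top}
If $\mu_1=1$, there is an isogeny $A_1'\to A_1$ as in Proposition \ref{prop:piece}.
\end{proposition}

\begin{proof}
The subgroup $B=B_1$ stabilizes $Y$, so $t\ge1$. Put $M'=M-M_1$. Then $\deg_MY=\binom r{g_1}M_1^{g_1}M'^{\,r-g_1}\cdot Y$. Apply Lemma \ref{lem:net} to $Y/B$ with the class $M'$. By Lemma \ref{lem:sections} and Propositions \ref{prop:eta} and \ref{prop:kappa}, we obtain a general coset of $B$ in $Y$ on which, after centring, every $s\in\mathcal S$ satisfies
\[
\ov E_s\cdot\ov M^{g_1}/\deg_MB\ll d^{O(n)}\zeta .
\]
By Lemma \ref{lem:sections} and \eqref{eq:eigen}, the divisors of zeros and poles of $s$ on this coset are $\ll dM$.

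The sum of all these divisors is ample. Otherwise there is a non-zero abelian subvariety $B'\subset B$ on whose general cosets in $Y$ no $s$ has a zero or a pole. Then all $Q_i|_{B'}$ are torsion, so $G$ contains an abelian subvariety that maps onto $B'$. The functions $sz^{m-m'}$ are regular, hence constant, on its general cosets over $Y$. It therefore preserves every $\{P_j=0\}$, which is impossible.

Select at most $g_1$ sections $s$ whose divisors of zeros have ample sum. Put $u(x)=\prod_ss(x+\tau_s)/s(x+\tau_s')$ for general torsion points $\tau_s,\tau'_s$ of $B$, again using isometries. This is a rational function on $B$ of height $\ll d^{O(n)}\zeta$. Its divisor of zeros is ample and $\ll dM$.

Lemma \ref{lem:net} gives a general fibre of $u(x)/u(x')$ in $B^2$ with $w\ll d^{O(n)}\zeta$. Its components are algebraically equivalent, so each component $D$ is ample. Lemma \ref{lem:slices}(1) gives $D^{2g_1}\ll d^{2g_1}\chi_1^2\ll d^{4g}$.

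Apply Lemma \ref{lem:bezout} $2g_1-2$ times, starting from the cycle $D$, with the divisor $D$ and $L=[D]$. We obtain a $1$-cycle of degree $D^{2g_1}$ and arithmetic degree $\ll d^{O(n)}\zeta$. Its components together generate $B^2$. They are not cosets, since they are not contained in the Ueno locus of $D$. Proposition \ref{prop:curves} gives an isogeny $A'\to B^2$ of degree $\ll d^{O(n)g_1}$, with $h^+(A')$ and $\ell(A')$ both $\ll d^{O(n)}\zeta$.

Over $\Qbar$ take $A_1'=B$, and use Faltings' inequality $2\hF(B)\le\hF(A')+\frac12\log\deg(A'\to B^2)$ together with Proposition \ref{prop:kappa}. Over a function field, let $A_1'$ be the quotient of $A'$ by the largest abelian subvariety killed by the first projection to $B$. Then $\ell(A_1')\le\ell(A')$ and $\deg(A_1'\to B)\le\deg(A'\to B^2)$, so \eqref{eq:lie} concludes.
\end{proof}

\begin{theorem}\label{thm:essmin}
There is an isogeny $A'\to A$ of degree $\ll d^{O(n^2)}$ such that $h^+(A')+\eta\ll d^{O(n)}\zeta$.
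\end{theorem}

\begin{proof}
Put $A'=\prod_iA_i'$. The height bound follows from Propositions \ref{prop:piece}, \ref{prop:eta}, \ref{prop:kappa} and \ref{prop:top}. With $E_i$ as in Lemma \ref{lem:slices}(3), add up the maps
\[
A_i'\to A_i\subset A/B_{i-1}\xrightarrow{\ \phi_{E_{i-1}}\ }(A/B_{i-1})^\vee\subset A^\vee .
\]
The resulting map $A'\to A^\vee$ sends $\prod_{j\ge i}A_j'$ into $(A/B_{i-1})^\vee$. On graded pieces it induces isogenies $A_i'\to A_i^\vee$ of degree
\[
\deg(A_i'\to A_i)\,\chi(E_{i-1}|_{A_i})^2\ll d^{O(n)g_i}\chi_i^3 .
\]
So it is an isogeny of degree $\ll d^{O(n^2)}\chi(M)^3$. Compose it with an isogeny $A^\vee\to A$ of degree at most $\chi(M)^{4g}$, and recall that $\chi(M)\ll d^g$.
\end{proof}

\subsection{Proof of main result}
It remains to pass from the essential minimum to an exceptional set of bounded degree.

\begin{lemma}\label{lem:exceptional}
Let $X\subset G$ be any subvariety of degree at most $d_1$. Suppose $H=\max\{\kappa,h(G)\}>0$, and let $m\ge2$ be an integer. Either the points of $X$ with $\hh\le H/m^2$ lie in a proper closed subset of degree $\ll m^{2n+2}d_1^2$, or $m\,\ess(X)\ll H\log(md_1)$.
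\end{lemma}

\begin{proof}
Embed $\ov G$ as in Lemma \ref{lem:tate}(2). The closure $V$ of $[m]X$ has degree $D\ll m^{2n}d_1$. Let $s$ be its dimension. The image $\Sigma\subset V$ of the points in question consists of points of Weil height $\ll H$. If a form of degree at most $2D$ vanishes on $\Sigma$ but not on $V$, its pullback gives the first alternative. Assume that there is no such form, and put $H'=H\log(2D)$.

Choose linear forms $\lambda_0,\dots,\lambda_s$ with no common zero on $V$, with coefficients in $k$ or in $\{0,\dots,D\}$ respectively. For each coordinate $x_j$, the image of $V$ under $(\lambda_0:\dots:\lambda_s:x_j)$ is a hypersurface. Its equation $F_j$ has degree $D_j\le D$ and is monic of degree $D_j$ in the last variable.

The forms of degree $2D_j$ that vanish on the image of $\Sigma$ are exactly the multiples of $F_j$. They form a subspace whose dimension is at least $2^{-s-1}$ times that of all forms of this degree, and it is cut out by linear equations of height $\ll D_jH'$. The absolute Siegel lemma, which is Zhang's theorem on successive minima for a linear subspace, gives a non-zero element of height $\ll D_jH'$. By Gelfond's inequality \cite[\S1.6]{BG}, $h(F_j)\ll D_jH'$.

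Consider a general fibre of $V\to\bbP^s$ over a point whose coordinates are roots of unity. On it, the mean of $\height(x_j/\lambda_0)$ is $\ll h(F_j)/D_j+\kappa\ll H'$. There are $\ll1$ coordinates, so the fibre contains a point of height $\ll H'$. Hence $\ess([m]X)\ll H'$. The second alternative follows from $\hh(mx)\ge m\hh(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $K$ be standard. Let $N\ll d^{O(n^2)}$ be the degree bound of Theorem \ref{thm:essmin}. Put $H=\max\{\kappa,h_N(G)\}$, where for now we allow only isogenies over $K$. Theorem \ref{thm:essmin} gives $H\ll d^{O(n)}\ess(X)$. In characteristic $0$ this uses Faltings' inequality over $\Qbar$, and the invariance of $\hF$ under isogenies over function fields.

If $H=0$ there is nothing to prove. Otherwise put $G'=G$ in characteristic $0$. In characteristic $p$, put $G'=G\times_AA'$ for an isogeny of degree at most $N$ with $h(G')\le2H$. We equip $A'$ with the pullback of $M$, so that $\hh$ and $\eta$ are unchanged. A component $X'$ of the preimage of $X$ has degree at most $Nd$ and the same essential minimum as $X$. Apply Lemma \ref{lem:exceptional} to $X'$. For a suitable $m\ll d^{O(n)}$ the second alternative fails, and the first proves the theorem.

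An arbitrary GVF embeds into an ultraproduct $F$ of rescaled standard fields $K_\alpha$ \cite[\S2.5]{Hul}, and the statement is invariant under rescaling. Embed $\ov X$ by $l(M+\rho)$ with $l\ll1$, and represent all data over the $K_\alpha$. The heights $\hh$, $\hF$ and $\hh(Q_i)$ commute with ultralimits \cite[\S2.4]{Hul}.

In characteristic $p$, choose isogenies $A'_\alpha\to A_\alpha$ of degree at most $N$ that nearly minimize the Faltings height. The $A'_\alpha$ have bounded Faltings height and bounded polarization degree. Their moduli points therefore have bounded height \cite[IX.3.2]{MB}, and they define an isogeny $A'\to A$ over $F$. So $h_N(G)\le\lim h_N(G_\alpha)$.

Each exceptional set lies on a hypersurface of degree $\ll d^{O(n^2)}$ that does not contain $X_\alpha$. The ultraproduct of their equations is a form over some extension field of $K$. It vanishes at all the $K$-points in question and does not vanish on $X$. By linear algebra, such a form exists over $K$.
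\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In characteristic $p$, an \'etale isogeny does not increase the Faltings height, as one sees by pulling back volume forms. By duality, an isogeny with multiplicative kernel does not decrease it. Isogenies of degree prime to $p$ have both properties, which gives the first assertion.

Let $A'\to A$ be an isogeny of ordinary abelian varieties. Let $\Gamma$ be the connected part of its kernel, of order $q$. It is contained in the kernel of the Frobenius $A'\to A'^{(q)}$, which is multiplicative. Hence $\hF(A)\le\hF(A'/\Gamma)\le\hF(A'^{(q)})=q\,\hF(A')$. It follows that $h(G)\le c_2\,h_{c_2}(G)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Fix an elliptic curve $E$, a point $Q\in E^\vee(K)$ with $\hh(Q)>0$, and a rational section $s$ of $Q$ with one zero and one pole. Put $t=n-1$. For $m\ge2$ let $G$ be given by $Q_i=Q^{m^{i-1}}$. The characters $u_i=z_{i+1}z_i^{-m}$ identify $G$ with $G_1\times\Gm^{t-1}$, where $G_1$ is the extension given by $Q$. Let $X$ be the irreducible hypersurface
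\[
z_1/s+u_1+\dots+u_{t-1}=1 .
\]
A translation that preserves $X$ fixes each $u_i$ and the function $z_1/s$, so it is trivial. Hence $X$ has trivial stabilizer and generates $G$. After clearing denominators, the equation has degree at most $m+1$ in each $z_i$, so $\deg X\ll m$.

Choose a general torsion point of $G_1$ and roots of unity $u_1,\dots,u_{t-2}$, and solve for $u_{t-1}$. The resulting points are Zariski dense in $X$. At these points $z_1,\dots,z_{t-1}$ have norm $1$ at every place, so $\hh=2\height(u_{t-1})$. This is bounded independently of $m$. On the other hand, $\hh(Q_t)=m^{2n-4}\hh(Q)$. Therefore $c_1m^{2n-4}$ must remain bounded.
\end{proof}

\end{document}
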